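\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathsf a}
\newcommand{\be}{\boldsymbol e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Hitchin metric near the cusps\\ of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

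\begin{abstract}
Let a compact Riemann surface degenerate to a union of three-punctured spheres.
We give a closed formula for the Hitchin metric on the moduli space of
$SL(2,\C)$-Higgs bundles, up to an error which is exponentially small in the
lengths of the necks. The formula is the one-loop metric predicted by gauge
theory. It holds on entire Hitchin fibers, and the Higgs field need not be large.
We also obtain a formula for the moduli space of stable bundles, and a
factorization of the K\"ahler form for any rank and any stable limit curve.

\vspace{.1in}
\noindent MSC: 53C07, 53C26, 14D21, 32G15, 81T13.\\
Keywords: harmonic bundle, Hitchin metric, nodal curve, Ooguri--Vafa potential
\end{abstract}

\section{Introduction}

\subsection{The Hitchin metric of a degenerating curve and the one-loop metric}

\subsubsection{Hitchin metric}

Let $X$ be a compact Riemann surface of genus $g\geq 2$. Let $\cM(X)$ be the
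moduli space of stable $SL(n,\C)$-Higgs bundles $(E,\theta)$ on $X$. By
\cite{Hi,Si1}, each of them has a unique Hermitian metric $h$ of determinant $1$
with $R(h)+[\theta,\theta^\dagger]=0$, the harmonic metric. Tangent vectors of
$\cM(X)$ correspond to trace-free harmonic $1$-forms $\tau$ with values in
$\End(E)$. The Hitchin metric is the hyperk\"ahler metric
\[
 g_H(\tau,\tau)=2\ii\int_X
 \tr\bigl(\tau^{1,0}\wedge(\tau^{1,0})^\dagger-\tau^{0,1}\wedge(\tau^{0,1})^\dagger\bigr).
\]
Let $\omega_H=-\im g_H$ be its K\"ahler form.

No closed formula for $g_H$ is known. If $X$ is fixed and $\theta$ becomes large,
$g_H$ approaches the semi-flat metric. See \cite{MSWW,DN,Fr,Mo2,Mo3}, and
\cite{Cao} for recent work in the parabolic case. The limit of small parabolic
weights is studied in \cite{FY,HHM}. In all of these works the curve is fixed.
We shall let the curve degenerate, and keep the Higgs field of finite size.

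\subsubsection{Coordinates near a cusp}
\label{sss:cusp}

Let $X_0$ be a stable curve whose normalization consists of $2g-2$ spheres. We
call it a cusp. On each sphere we place the three punctures at $0,1,\infty$, with
the coordinates $z_1=z$, $z_2=1-z$ and $z_3=1/z$. Each of the $N=3g-3$ nodes $e$
joins two punctures $i$ and $i'$. Let $X_s$ be the smoothing given by
$z_iz_{i'}=s_e$. Let $S_e$ be the circle $|z_i|=|s_e|^{1/2}$, oriented
counterclockwise in $z_i$. We set
\[
 \ell_e=-\log|s_e|,\qquad \ell=\min_e\ell_e,\qquad \bar\ell=\max_e\ell_e .
\]
Throughout the paper, $\ell$ is large and $\bar\ell\leq e^{\sqrt\ell}$. This holds
along every holomorphic arc of smooth curves $X_s$ tending to $X_0$.

Let $n=2$. A sphere which meets the nodes $e_1,e_2,e_3$, not necessarily distinct,
determines four vectors
\[
 e_1+e_2+e_3,\qquad -e_1+e_2+e_3,\qquad e_1-e_2+e_3,\qquad e_1+e_2-e_3
\]
in $\Z^N$. Let $\cW$ be the list of these $8g-8$ vectors. We set
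\[
 \cU=\{m\in\C^N\mid m_e\neq0\text{ for all }e,\quad w\cdot m\neq 0\text{ for all }w\in\cW\}.
\]
For $m\in\cU$, let $q_{s,m}$ be the quadratic differential on $X_s$ whose square
root $\eta$ has the period $2\pi\ii\, m_e$ along $S_e$ (see \S\ref{ss:base}).
Consider the point of a Hitchin section whose Higgs field has the eigenvalues
$\pm\eta$. We cut this Higgs bundle along each $S_e$, and reglue it by
$\exp(\xi_e\theta/\eta)$. Then $(m,\xi)$ are local holomorphic coordinates of
$\cM(X_s)$.

\subsubsection{One-loop metric}

The Ooguri--Vafa potential is the following function of $(a,m)\in\R\times\C$:
\begin{equation}\label{eq:U}
 U(a,m)=\lim_{M\to\infty}\Bigl(\sum_{|k|\leq M}\frac{1}{\sqrt{(a+k)^2+4|m|^2}}-2\log M\Bigr).
\end{equation}
It is smooth outside $\Z\times\{0\}$, and it satisfies
$(\del_a^2+\del_m\del_{\bar m})U=0$. For $m\neq0$, Poisson summation gives
$U=-2\log|m|+4\sum_{k\geq1}K_0(4\pi k|m|)\cos(2\pi ka)$. For
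$(m,a)\in\cU\times\R^N$, we set
\begin{equation}\label{eq:Phi}
 \Phi_e(m,a)=2\ell_ea_e-2\int_0^{2a_e}U(x,2m_e)\,dx
 +\frac12\sum_{w\in\cW}w_e\int_0^{w\cdot a}U(x+\tfrac12,w\cdot m)\,dx .
\end{equation}
The Jacobian matrix $V_{ef}=\del\Phi_e/\del a_f$ is
\[
 V_{ef}=\bigl(2\ell_e-4U(2a_e,2m_e)\bigr)\delta_{ef}
 +\frac12\sum_{w\in\cW}w_ew_f\,U(w\cdot a+\tfrac12,w\cdot m).
\]
For $m$ in a compact set, we have $V_{ef}=2\ell_e\delta_{ef}+O(1)$. Hence the
equations $\xi_e+\bar\xi_e=\Phi_e(m,a)$ define $a$ as a function of $(m,\xi)$.
Let $(V^{ef})$ be the inverse of $V$. The one-loop metric is
\begin{equation}\label{eq:gs}
 g_s=8\pi\sum_{e,f}\bigl(V_{ef}\,dm_e\,d\bar m_f+V^{ef}\,\vartheta_e\,\bar\vartheta_f\bigr),
 \qquad
 \vartheta_e=d\xi_e-\sum_f\frac{\del\Phi_e}{\del m_f}\,dm_f .
\end{equation}
It has the generalized Gibbons--Hawking form of \cite{HKLR}.

\subsubsection{The weak coupling prediction}

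According to Gaiotto \cite{Ga}, a curve near a cusp corresponds to a weakly
coupled gauge theory. It has an $SU(2)$ vector multiplet for each node and a
trifundamental matter field for each sphere. According to Gaiotto--Moore--Neitzke
\cite{GMN2}, $\cM(X)$ is the Coulomb branch of this theory compactified on a
circle. At one loop, each charged field contributes an Ooguri--Vafa potential,
with weight $1$ for matter and $-2$ for vectors \cite{OV,SS,SW,GMN1,CDP}.
Together, these statements predict that $g_H$ equals $g_s$ up to non-perturbative
corrections. Our main theorem confirms the prediction.

\begin{thm}[Theorem \ref{thm:main}]
For any compact subset $K\subset\cU$, there exist $B,\delta>0$ such that
\[
 |g_H-g_s|_{g_s}\leq Be^{-\delta\ell}
\]
for large $\ell$, at every point $(m,\xi)$ with $m\in K$ and
$|\re\xi_e|\leq\ell_e$. These points fill the Hitchin fibers over $q_{s,m}$.
\end{thm}

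In this limit the Bessel terms in $V$ do not tend to $0$, whereas the error does.
So the theorem determines infinitely many corrections to the semi-flat
approximation at once.

Earlier work on degenerating curves concerns the solutions rather than the metric
on their moduli space. Wolf \cite{Wo} studied harmonic maps, and
Daskalopoulos--Wentworth \cite{DW} studied flat unitary connections. The closest
result is due to Swoboda \cite{Sw}, who glued logarithmic solutions of rank $2$
on a nodal curve. A physical discussion of such limits is in \cite{GM}. To our
knowledge, the asymptotic form of $g_H$ had not been established.

\subsubsection{Stable bundles, and other degenerations}

The same method applies to the moduli space of stable bundles, on which $g_H$ is
the classical $L^2$-metric. We set $\gamma(x)=\Gamma(x)/\Gamma(1-x)$. Let $\Pi$ be
the open polytope $\{b\in\R^N\mid 0<w\cdot b<1\ (w\in\cW)\}$ of \cite{JeW}. We set
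\begin{equation}\label{eq:Psi}
 \Psi_e(b)=2\ell_eb_e+2\log\gamma(2b_e)-\frac12\sum_{w\in\cW}w_e\log\gamma(w\cdot b).
\end{equation}
Let $E^0(\xi)$ be the bundle glued from trivial bundles on the spheres as in
\S\ref{ss:NS}.

\begin{thm}[Theorem \ref{thm:NS}]
Let $\xi+\bar\xi=\Psi(b)$ with $b$ in a compact subset of $\Pi$. Then $E^0(\xi)$
is stable for large $\ell$, and
$g_H=8\pi\sum(\del\Psi/\del b)^{-1}_{ef}\,d\xi_e\,d\bar\xi_f+O(e^{-\delta\ell})$.
\end{thm}

For any rank and any stable curve $X_0$, the parameters $m_e$, $a_e$ and
$\phi_e=\im\xi_e$ become diagonal matrices. The components of $X_0$ then carry
further parameters.

\begin{thm}[Theorem \ref{thm:general}]
Over a generic spectral curve of $X_0$, we have
\[
 \omega_H=\omega_0+2\pi\sum_e\tr\bigl(2\ii\,\ell_e\,dm_e\wedge d\bar m_e+da_e\wedge d\phi_e\bigr)
 +O(e^{-\delta\ell}).
\]
The form $\omega_0$ is independent of $s$ and $\phi$. On the level sets of
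$(m,a)$, it is the K\"ahler form of the Hitchin metric for parabolic Higgs bundles
on the normalization of $X_0$.
\end{thm}

\begin{rem}
We compute $\omega_0$ only for $n=2$ at a cusp. Apart from the case $\theta=0$, we
do not treat singular spectral curves on $X_s$.
\end{rem}

\subsection{Outline}

\subsubsection{Reduction to contour integrals}

Our starting point is the method of Mochizuki \cite{Mo2}, which develops an idea
of Dumas--Neitzke \cite{DN}. A local holomorphic function $\alpha$ on the spectral
curve gives an endomorphism $F_\alpha$ which commutes with $\theta$. With its help,
the Stokes formula moves an $L^2$-product away from the region where $h$ is unknown,
onto a circle where $h$ is nearly diagonal. The abelian ambiguity which remains is
fixed by locally defined symmetric pairings, as in \cite{LM,MS}.

We use this idea on the necks, with $\alpha=\pm1$ on the two sheets. The pairs of
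pants take the place of the discs around the branch points. The outcome is an exact
formula for $g_H$ in terms of $N$ contour integrals (Corollary \ref{cor:exact}).

\subsubsection{Gluing}

On each component of $X_0$ we take the harmonic metric with weights $a_i$. At the
puncture $i$ it is asymptotic to $|z_i|^{2a_i}e^{c_i}$, in the frame normalized by
the symmetric pairing. These metrics glue when $\xi+\bar\xi$ is a certain
combination of $\ell_ea_e$ and the $c_i$. The contour integrals then equal $a_e$ up
to a small error. So $g_H$ has the form \eqref{eq:gs}, where $\Phi$ is built from
the unknown functions $c_i$.

\subsubsection{The three-punctured sphere}

We determine $c_i$ without solving the Hitchin equation. Since $\omega_H$ is
closed in genus $2$, the $c_i$ satisfy an overdetermined linear system in $(m,a)$.
This system propagates $\del c_i/\del a_j$ from the locus $m=0$, where the
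hypergeometric equation computes it. The symmetric pairing fixes the constants of
integration.

\section{Preliminaries}

\subsection{Some notation}

Let $X_0$ be any stable curve, and let $Y$ be its smooth locus. At each puncture
$i$ of $Y$ we fix a coordinate $z_i$, so that the discs $|z_i|<1/3$ are disjoint.
We define $X_s$, $S_e$, $\ell$ and $\bar\ell$ as in \S\ref{sss:cusp}. If we cut
$X_s$ along the $S_e$, we obtain a subsurface $Y_s\subset Y$. We fix a conformal
metric on $Y$ which equals $|dz_i/z_i|^2$ on the ends. It induces metrics of
uniformly bounded geometry on the $X_s$.

An estimate $O(|z_i|^\delta)$ is understood to hold for every derivative on the
surface and in the parameters, locally uniformly in the parameters. We write
$A\approx A'$ if $A-A'=O(e^{-\delta\ell})$ in the same sense. We never
differentiate in $s$. The number $\delta>0$ may decrease from line to line. Since
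$\bar\ell\leq e^{\sqrt\ell}$, the relation $\approx$ is preserved under
multiplication by powers of $\bar\ell$.

Let $\ft$ be the space of real trace-free diagonal $n\times n$ matrices. If $n=2$,
we identify a number $x$ with $x\sigma$, where $\sigma=\operatorname{diag}(1,-1)$.
By \emph{the cusp case} we mean that $n=2$ and $X_0$ is a cusp.

\subsection{Spectral curves}
\label{ss:base}

The spaces $\bigoplus_{k=2}^nH^0(X_s,\omega_{X_s}^{k})$, where $\omega_{X_s}$ is
the dualizing sheaf, form a holomorphic vector bundle over a polydisc around
$s=0$. An element $q$ defines the spectral curve $\pi:\Sigma\to X_s$ by
$P(\eta)=\eta^n-\sum q_k\eta^{n-k}=0$. For $s=0$, we call $q$ generic if the
following holds.
\begin{itemize}
\item At each node, the $n$ residues of $\eta$ are distinct.
\item Over each component of $Y$, $\Sigma$ is smooth and connected.
\end{itemize}

We work near a generic $q$, and we order the sheets near each node. For some
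$\rho>0$, the eigenvalues on $\{|z_i|,|z_{i'}|\leq\rho\}$ are holomorphic functions
of $(z_i,z_{i'},s,q)$ multiplied by $dz_i/z_i$. Their periods along $S_e$ form a
matrix $2\pi\ii\,m_e\in\ft\otimes\C$, which is holomorphic up to $s=0$. At $s=0$
the residues can be prescribed freely, because $H^1(K^k((k-1)D))=0$ on a stable
pointed curve with divisor $D$ and $k\geq2$. Hence we can complete $m$ to local
coordinates $(m,u)$ on the fibers of the vector bundle. We have
$q_{s,m,u}\approx q_{0,m,u}$ on $Y_s$. The spectral curve is smooth for large $\ell$.

In the cusp case there is no $u$. On a sphere with residues $m_1,m_2,m_3$,
\[
 q_{0,m}=\frac{m_3^2z^2+(m_2^2-m_1^2-m_3^2)z+m_1^2}{z^2(1-z)^2}\,dz^2 .
\]
The discriminant of the numerator is $-\prod w\cdot m$, the product being over the
four vectors of this sphere. So $q_{0,m}$ is generic exactly when $m\in\cU$.

\subsection{Symmetric pairings and regluing}
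\label{ss:reglue}

We choose $K^{1/2}$ on $X_s$. The Hitchin section gives the Higgs bundle
$E_q=\pi_*\pi^*K^{(n-1)/2}$. It has the non-degenerate symmetric pairing
$C(x,y)=\tr_{\Sigma/X_s}(xy/P'(\eta))$, for which $\theta$ is self-adjoint. Where
the sheets are ordered, we obtain a $C$-orthonormal eigenframe $\be$ with
$|\det\be|=1$. Around a neck, $\be$ may change by an overall sign. This does not
affect the matrix of a metric or of an endomorphism. For $n=2$, up to constant
factors of modulus $1$,
\begin{equation}\label{eq:frame}
 E_q=K^{1/2}\oplus K^{-1/2},\qquad
 \theta=\begin{pmatrix}0&q\\1&0\end{pmatrix},\qquad
 e^\pm=\frac1{\sqrt2}\bigl(\eta^{1/2},\pm\eta^{-1/2}\bigr).
\end{equation}
We use the same construction on $Y$, with the restricted spin structure. A change
of $K^{1/2}$ twists by a flat line bundle of order $2$, which has no effect on
harmonic metrics.

In each component of $Y$ we choose a small disc over which $\Sigma$ is unramified.
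The $\ft\otimes\C$-valued forms $\del\eta/\del u_j$ at $s=0$ are linearly
independent on the union of these discs. Let $\mathcal T$ be a space of
$\ft\otimes\C$-valued $(0,1)$-forms with support in the discs, which is dual to
their span under $\int\tr(\,\cdot\wedge\cdot\,)$. For $\beta\in\mathcal T$, we add
$\beta$ to the Cauchy--Riemann operator of $E_q$ in the frame $\be$. We set
$p=(m,u,\beta)$, and we denote the resulting Higgs bundle on $Y$ by $E(p)$.

On $X_s$ we do the same, and then cut along the $S_e$. For $\xi_e\in\ft\otimes\C$,
we identify the frame $\be$ on the side $i'$ with the frame $\be\exp(\xi_e)$ on
the side $i$. We obtain a Higgs bundle $E(p,\xi)$. It is stable, since $\Sigma$ is
irreducible. In the cusp case $p=m$, and the pairing $C$ survives on each pair of
pants.

\begin{lem}\label{lem:chart}
For large $\ell$, $(p,\xi)$ are local holomorphic coordinates of $\cM(X_s)$. In the
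cusp case, every point of the Hitchin fiber over $q_{s,m}$ is $E(m,\xi)$ for some
$\xi$ with $|\re\xi_e|\leq\ell_e$.
\end{lem}

\begin{proof}
The pair $(\beta,\xi)$ acts on the fiber through a homomorphism to the Prym
variety of $\Sigma$. We pair its differential with the holomorphic $1$-forms
$\del\eta/\del m$ and $\del\eta/\del u$ on $\Sigma$. The direction $\xi_e$ gives
the periods over $S_e$. Hence the matrix of pairings is block triangular, and it is
invertible for large $\ell$. This proves the first claim. For $n=2$ the Prym variety
is connected \cite{Hi}, so the homomorphism is surjective.

In the cusp case, let $\nu=\del\eta/\del m_f$. Over a pair of pants, $\Sigma$ is a
sphere with six holes, and the periods of $\nu$ lie in $2\pi\ii\,\Z$. Let
$\alpha=\exp\int\nu$, where the integral starts at a ramification point. The values
of $\alpha$ on the two sheets are mutually inverse. So multiplication by $\alpha$
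is an automorphism $F_\alpha$ of determinant $1$ of the Higgs bundle on the pair of
pants. On the first sheet over the neck $e$, we have
$\nu=(\delta_{ef}+O(|z_i|+|z_{i'}|))\,dz_i/z_i$. Hence the functions $\alpha$ of the
two sides differ by a constant factor, whose modulus is
$\exp(\delta_{ef}\ell_e+O(1))$. Therefore $\xi\mapsto E(m,\xi)$ has a period with
real part $(\delta_{ef}\ell_e+O(1))_e$. Reducing $\xi$ modulo these $N$ periods, we
obtain $|\re\xi_e|\leq\ell_e/2+O(1)$.
\end{proof}

\subsection{Harmonic $1$-forms and contour integrals}

\subsubsection{Harmonic representatives in a family}

We set $D''=\delbar_E+\operatorname{ad}\theta$. For an $\End(E)$-valued $1$-form,
we set $j\tau=(\tau^{1,0})^\dagger-(\tau^{0,1})^\dagger$. The map $j$ is
anti-unitary, $j^2=-1$, and
\begin{equation}\label{eq:j}
 g_H(\tau_1,\tau_2)=2\ii\int_X\tr(\tau_1\wedge j\tau_2).
\end{equation}
The equation $D''j\tau=0$ is the adjoint of
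$(\del_{E,h}+\operatorname{ad}\theta^\dagger)\tau=0$. So $\tau$ is harmonic if and
only if $D''\tau=D''j\tau=0$.

Consider a holomorphic family of stable Higgs bundles on $X$. Let $H$ be the matrix
of the harmonic metric in a local frame which is holomorphic also in the
parameters. For a $(1,0)$-vector $v$ of the parameter space, we set
$\nabla_v=v+H^{-1}v(H)$. The next lemma is well known; see \cite{BS}.

\begin{lem}\label{lem:rep}
The harmonic representative of $v$ is $\tau_v=[\nabla_v,\delbar_E+\theta]$. We have
$j\tau_v=\bar v(H^{-1}\del H+\theta^\dagger)$.
\end{lem}

\begin{proof}
The commutator of $\delbar_E+\theta$ with any lift of $v$ is a $D''$-closed form
which represents $v$. We have $(\nabla_v\theta)^\dagger=\bar v(\theta^\dagger)$. The
curvature of the Chern connection on the total space is skew-Hermitian, so
$(\delbar(H^{-1}vH))^\dagger=\bar v(H^{-1}\del H)$. This gives the formula for
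$j\tau_v$. We apply $\bar v$ to $\delbar(H^{-1}\del H)+[\theta,\theta^\dagger]=0$.
Since $\bar v(\theta)=0$, we obtain $D''j\tau_v=0$.
\end{proof}

\subsubsection{An exact formula for the Hitchin metric}

We consider the cusp case. Near $S_e$ we use the frame $\be$ of the side $i$, in
which $\theta=\eta\sigma$. Since $\sigma$ commutes with $\theta$, the Hitchin
equation gives
\[
 \delbar\tr(\sigma H^{-1}\del H)=-\tr(\sigma[\theta,\theta^\dagger])=0.
\]
A closely related holomorphic $1$-form appears in \cite{Mo3}. We define a
complex-valued function of $(m,\xi)$ by
\[
 \fl_e=\frac1{4\pi\ii}\int_{S_e}\tr(\sigma H^{-1}\del H).
\]
We write $\del_e=\del/\del\xi_e$.

\begin{prop}\label{prop:flux}
For any $v$, we have $g_H(\del_e,v)=8\pi\,\bar v(\fl_e)$ and
$g_H(v,j\del_e)=8\pi\,v(m_e)$.
\end{prop}

\begin{proof}
Let $\chi$ be a function near $S_e$ which goes from $0$ on the side $i'$ to $1$ on
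the side $i$. On the cut surface the family does not depend on $\xi_e$, so $\del_e$
has a trivial lift there. The lift of the side $i$ exceeds that of the side $i'$ by
$\sigma$. We join them by means of $\chi$. This shows that $\del_e$ is represented
by the cocycle $-\delbar\chi\cdot\sigma$.

Let $\tau$ be any $D''$-closed $1$-form. Then $\tr(\sigma\tau^{1,0})$ is
holomorphic near $S_e$. By the Stokes formula,
\[
 2\ii\int_X\tr(\tau_{\del_e}\wedge\tau)
 =-2\ii\int d\chi\wedge\tr(\sigma\tau^{1,0})
 =-2\ii\int_{S_e}\tr(\sigma\tau^{1,0}).
\]
For $\tau=j\tau_v$, this is the first claim by Lemma \ref{lem:rep}. For
$\tau=\tau_v$, the left hand side is $g_H(v,j\del_e)$ by \eqref{eq:j}, and
$\tr(\sigma\tau_v^{1,0})=2v(\eta)$. This gives the second claim.
\end{proof}

\begin{cor}\label{cor:exact}
The matrix $W_{ef}=\del\fl_e/\del\bar\xi_f$ is Hermitian and positive definite. If
$(W^{ef})$ is its inverse, then
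\[
 g_H=8\pi\sum_{e,f}\bigl(\overline{W^{ef}}\,dm_e\,d\bar m_f
 +W^{ef}\,\del\bar\fl_e\,\delbar\fl_f\bigr).
\]
\end{cor}

\begin{proof}
By Proposition \ref{prop:flux}, the $\del_e$ are orthogonal to the $j\del_f$. These
$2N$ vectors form a basis. The two Gram matrices are $8\pi W$ and
$8\pi\overline W$. The products of $v$ with the basis vectors are
$8\pi\,v(\bar\fl_e)$ and $8\pi\,v(m_e)$. The formula follows.
\end{proof}

\section{Harmonic metrics on degenerating curves}

\subsection{Punctured surfaces}

\subsubsection{Dependence on parameters}

Let $\nabla$ be an $SU(n)$-connection on a Hermitian bundle, and let $\theta$ be a
Higgs field which is holomorphic for it. For a trace-free Hermitian endomorphism
$\psi$, let $\mathcal F(\psi)$ be the value of
$\ii\Lambda(R+[\theta,\theta^\dagger])$ on the pair
$e^{\psi/2}\cdot(\nabla,\theta)$. Then $e^\psi$ is a harmonic metric if and only if
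$\mathcal F(\psi)=0$. The derivative $L$ of $\mathcal F$ at $0$ is a self-adjoint
operator of Laplace type, and $\langle L\psi,\psi\rangle=\|D''\psi\|^2$. We call the
pair irreducible if $D''\psi=0$ implies $\psi=0$.

\begin{lem}\label{lem:IFT}
Let $(\nabla_x,\theta_x)$ be a smooth family of such pairs on a component of $Y$.
Suppose that, in a unitary frame on each end,
\[
 \nabla_x=d+\ii\,a_i(x)\,d\arg z_i+O(|z_i|^\delta),\qquad
 \theta_x=m_i(x)\,dz_i/z_i+O(|z_i|^\delta),
\]
where $a_i\in\ft$ and $m_i\in\ft\otimes\C$. Suppose also the following at $x_0$.
\begin{itemize}
\item The pair is an irreducible solution of the Hitchin equation.
\item $(r(a_i),r(m_i))\notin\Z\times\{0\}$ for each $i$ and each root $r$ of $SL(n)$.
\end{itemize}
Then, near $x_0$, there exists a smooth family of harmonic metrics $e^{\psi_x}$ such
that $\psi_x=c_i(x)+O(|z_i|^{\delta})$ on each end, with smooth $\ft$-valued
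functions $c_i$.
\end{lem}

\begin{proof}
Let $C^{k,1/2}_\epsilon$ be the H\"older space with the weight $|z_i|^\epsilon$ on
the ends, for a small $\epsilon>0$. Let $\mathcal B$ be the space of $\psi$ which
differ from an element of $C^{2,1/2}_\epsilon$ by a constant in $\ft$ on each end.
Such constants commute with $a_i$ and $m_i$. Hence
$(x,\psi)\mapsto\mathcal F_x(\psi)$ is a smooth map with values in
$C^{0,1/2}_\epsilon$.

On the end $i$, $L$ is asymptotic to a positive multiple of $-\del_t^2+B_i$, where
$t=\log|z_i|$ and $B_i\geq0$ is an operator on the circle. The second assumption
says that $\ker B_i=\ft$. For such a self-adjoint operator, the theory of
Lockhart--McOwen \cite{LMc} shows that
$L:C^{2,1/2}_\epsilon\to C^{0,1/2}_\epsilon$ is Fredholm of index
$-\sum_i\dim\ker B_i$. So $L$ has index $0$ on $\mathcal B$. If $\psi\in\mathcal B$
and $L\psi=0$, we may integrate by parts, because $\psi$ is bounded and $D''\psi$
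decays. We obtain $D''\psi=0$, hence $\psi=0$. The claim follows from the implicit
function theorem and elliptic regularity.
\end{proof}

\subsubsection{The asymptotic constants}

\begin{prop}\label{prop:ends}
For any $a_i\in\ft$, $E(p)$ has a unique harmonic metric $h_{p,a}$ of determinant
$1$ whose matrix in the frame $\be$ is mutually bounded with $|z_i|^{2a_i}$ on each
end. This matrix is
\begin{equation}\label{eq:ends}
 |z_i|^{a_i}\exp(c_i+\kappa_i)\,|z_i|^{a_i},\qquad \kappa_i=O(|z_i|^\delta),
\end{equation}
where $c_i\in\ft$ is a smooth function of $(p,a)$.
\end{prop}

\begin{proof}
We work on one component. Let $k$ be a metric of determinant $1$ whose matrix is
$|z_i|^{2a_i}$ on the ends. It solves the Hitchin equation outside a compact set.
There is no proper Higgs subbundle, because the spectral curve is irreducible. Simpson's
theorem \cite[Theorem 6]{Si2} applies to a stable Higgs bundle of degree $0$ with
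such an initial metric. It gives a harmonic metric $h$ which is mutually bounded
with $k$. The determinant of $h$ is constant, and we normalize it.

If $h'$ is another such metric, $\tr(h^{-1}h')$ is bounded and subharmonic. So it is
constant, and $D''(h^{-1}h')=0$. A Hermitian endomorphism killed by $D''$ has
constant eigenvalues, and its eigenspaces are Higgs subbundles. Hence it is scalar.
This proves uniqueness, and also irreducibility.

We fix $(p,a)$. Interior estimates bound all derivatives of $k^{-1}h$. We use the
asymptotic orthogonality of \cite[Corollary 2.6]{Mo1}. It says that if the
eigenvalues of a harmonic bundle on the unit disc are nearly constant, of size
$O(d)$, and separated by $d$, then the eigenlines are orthogonal up to
$O(e^{-\epsilon d})$ on a smaller disc. We apply it to discs of radius comparable to
$-\log|z_i|$ in the universal cover of an end. By interpolation, the off-diagonal
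part of $k^{-1}h$ is $O(|z_i|^\delta)$. By the Hitchin equation, the logarithms of
the diagonal entries have Laplacian $O(|z_i|^\delta)$. They are bounded on a
half-cylinder, so they converge exponentially. This proves \eqref{eq:ends} for fixed
parameters.

Finally, choose $k$ smoothly in $x=(p,a)$, and write $h=ke^{\psi_0}$ at $x_0$. We
transform the whole family of pairs given by $k$ by $e^{\psi_0/2}$. Lemma
\ref{lem:IFT} applies to the result. By uniqueness, the metrics which it produces are
the $h_{p,a}$.
\end{proof}

\begin{lem}\label{lem:sym}
In the cusp case, $c_i(m,0)=0$.
\end{lem}

\begin{proof}
The pairing $C$ identifies $E(m)$ with its dual, with the transposed Higgs field. So
the dual of $h_{m,0}$ is a harmonic metric of $E(m)$. Since $\be$ is
$C$-orthonormal, its matrix tends to $e^{-c_i}$. By uniqueness, it equals $h_{m,0}$.
\end{proof}

\subsection{Gluing}

Given $a_e\in\ft$, we use the weights $a_i=a_e$ and $a_{i'}=-a_e$. For
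$\phi_e\in\ft$, we set
\begin{equation}\label{eq:match}
 \widehat\Phi_e(p,a)=2\ell_ea_e-c_i(p,a)+c_{i'}(p,a),\qquad
 \xi_e=\tfrac12\widehat\Phi_e(p,a)+\ii\,\phi_e .
\end{equation}
Let $(p,a)$ stay in a compact set. For large $\ell$, the map
$(p,a,\phi)\mapsto(p,\xi)$ is a change of coordinates. Each derivative of it and of
its inverse is bounded by a power of $\bar\ell$.

\subsubsection{Approximate solutions}

We define a metric $\widetilde h$ of $E(p,\xi)$. Over $Y_s$, the bundles $E(p,\xi)$
and $E(p)$ have the same underlying smooth bundle. Outside the discs $|z_i|<\rho$, we
set $\widetilde h=h_{p,a}$. On $|z_i|\leq\rho/2$, we prescribe the matrix
\eqref{eq:ends} in the eigenframe $\be$ \emph{of $X_s$}. Here we cut off $\kappa_i$
within distance $2$ of $S_e$, so that it vanishes within distance $1$. On
$\rho/2\leq|z_i|\leq\rho$, the two definitions agree up to $\approx$, and we
interpolate.

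At $S_e$, the matrix on the side $i$ is $\exp(-\ell_ea_e+c_i)$. On the side $i'$ it is
$\exp(\ell_ea_e+c_{i'})$. By \eqref{eq:match}, their ratio is $\exp(2\re\xi_e)$. Since
$z_iz_{i'}=s_e$, the two sides fit together smoothly.

Let $(\widetilde\nabla,\widetilde\theta)$ be the corresponding pair, written in
unitary frames. Near $S_e$ it is diagonal, and the frames are glued by
$\exp(\ii\,\phi_e)$. We absorb this factor by adding $-\ii\,\phi_e\,d\chi$ to the
connection, where $\chi$ is as in Proposition \ref{prop:flux}. The pairs then live on
a fixed bundle. Apart from this last term, they agree on $Y_s$, up to $\approx$, with
the pairs of $h_{p,a}$. In particular their derivatives in $(p,a,\phi)$ are bounded
independently of $s$, and $\mathcal F(0)\approx0$.

\subsubsection{Exact solutions}

\begin{prop}\label{prop:glue}
The harmonic metric of $E(p,\xi)$ is $\widetilde he^\psi$ with $\psi\approx0$.
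\end{prop}

\begin{proof}
Choose a compact subsurface $Z\subset Y$ which contains all branch points, and whose
complement consists of the ends. The pair of $h_{p,a}$ is irreducible on each
component of $Z$. By the Rellich theorem,
\[
 \|\psi\|^2_{L^2_1(Z)}\leq B\,\|D''\psi\|_{L^2(Z)}^2
\]
for trace-free Hermitian $\psi$, locally uniformly in $(p,a)$. This inequality
persists for $(\widetilde\nabla,\widetilde\theta)$ when $\ell$ is large. On the necks,
we integrate $|d|\psi||\leq|\widetilde\nabla\psi|$ starting from $Z$. We obtain
$\|\psi\|_{L^2}^2\leq B\bar\ell^{\,2}\langle L\psi,\psi\rangle$ on $X_s$. The area of
$X_s$ is $O(\bar\ell)$. By local Schauder estimates, the norm of
$L^{-1}:C^{k,1/2}\to C^{k+2,1/2}$ is $O(\bar\ell^{\,3})$.

Write $\mathcal F(\psi)=\mathcal F(0)+L\psi+Q(\psi)$. In these norms, we have
\[
 \|Q(\psi)-Q(\psi')\|\leq B(\|\psi\|+\|\psi'\|)\|\psi-\psi'\|
\]
on the unit ball. Hence $\psi\mapsto-L^{-1}(\mathcal F(0)+Q(\psi))$ is a contraction
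on the ball of radius $\bar\ell^{-4}$. Its fixed point has norm $O(e^{-\delta\ell})$,
and it is smooth in the parameters.

We now differentiate $\mathcal F(\psi)=0$ in the parameters. Each derivative of $\psi$
solves a linear equation whose operator is $L+O(\|\psi\|)$. Every term on the right
hand side contains a derivative of $\mathcal F(0)$, or $\psi$, or a lower derivative of
$\psi$. By induction, $\psi\approx0$.
\end{proof}

\begin{cor}\label{cor:a}
In the cusp case, $\fl_e\approx a_e$.
\end{cor}

\begin{proof}
Near $S_e$, we have
$H^{-1}\del H=a_e\sigma\,dz_i/z_i+e^{-\psi}\del_{E,\widetilde h}\,e^\psi$, and
$|\sigma|_{\widetilde h}=\sqrt2$.
\end{proof}

\subsection{The K\"ahler form in any rank}

Let $\omega^\flat$ be the $2$-form on the space of pairs $(\nabla,\theta)$ which is
given by the integral defining $\omega_H$. The form $\omega_H$ is the symplectic
reduction of $\omega^\flat$ \cite{Hi}. So the two have the same pull-back to any smooth
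family of solutions. In the same way, $\omega^\flat$ defines the K\"ahler form for
harmonic bundles on $Y$ with fixed residues and weights; see \cite{BB}.

\begin{thm}\label{thm:general}
There exists a $2$-form $\omega_0$ in the variables $(p,a)$, independent of $s$, such
that
\[
 \omega_H\approx\omega_0+2\pi\sum_e\tr\bigl(2\ii\,\ell_e\,dm_e\wedge d\bar m_e+da_e\wedge d\phi_e\bigr).
\]
Its restriction to a level set of $(m,a)$ is the K\"ahler form of the family
$(E(p),h_{p,a})$ on $Y$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:glue}, we may evaluate $\omega^\flat$ on the family
$(\widetilde\nabla,\widetilde\theta)$. A variation of $\phi_e$ has the $(0,1)$-part
$-\ii\,\dot\phi_e\,\delbar\chi$. On its support, a variation of $a_e$ has the
$(0,1)$-part $-\dot a_e\,d\bar z_i/2\bar z_i$. The terms involving $\phi$ therefore add
up to $2\pi\sum\tr(da_e\wedge d\phi_e)$.

The remaining terms are given, up to $\approx$, by the integral over $Y_s$ of the
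density of $\omega^\flat$ for the family $h_{p,a}$. By \eqref{eq:ends}, this density is
$2\ii\tr(dm_e\wedge d\bar m_e)+O(|z_i|^\delta)$ on the two ends at $e$. The neck has
area $2\pi\ell_e$ plus a constant. After we subtract
$4\pi\ii\sum\ell_e\tr(dm_e\wedge d\bar m_e)$, the integral converges exponentially as
$\ell\to\infty$. Let $\omega_0$ be the limit. If $m$ and $a$ are fixed, nothing is
subtracted.
\end{proof}

\section{Comparison of the Hitchin metric and the one-loop metric}

From now on we consider the cusp case. For one sphere, let $c_i(m,a)$ $(i=1,2,3)$ be the
constants for the residues $(m_1,m_2,m_3)$ and the weights $(a_1,a_2,a_3)$. They are
defined on the connected set $\cU_3\times\R^3$, where $\cU_3$ is given by $m_i\neq0$ and
$m_1\pm m_2\pm m_3\neq0$. Exchanging $e^+$ and $e^-$ at the puncture $j$ changes the
signs of $m_j$, $a_j$ and $c_j$ only. Hence
\begin{equation}\label{eq:hat}
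 \widehat\Phi_e=2\ell_ea_e-c_i-c_{i'},
\end{equation}
where each $c_i$ is now evaluated at the values $(m_f,a_f)$ of the three nodes of its
sphere.

\subsection{The form of the metric}

Let $\widehat V$, $\widehat\vartheta$ and $\widehat g_s$ be obtained from $\widehat\Phi$
as $V$, $\vartheta$ and $g_s$ are obtained from $\Phi$.

\begin{prop}\label{prop:shape}
The matrix $\widehat V$ is symmetric, and $g_H\approx\widehat g_s$. Moreover,
\begin{equation}\label{eq:PDE}
 \bigl(\del_{a_j}\del_{a_k}+\del_{m_j}\del_{\bar m_k}\bigr)c_i=0\qquad(1\leq i,j,k\leq3).
\end{equation}
\end{prop}

\begin{proof}
Differentiating $\xi+\bar\xi=\widehat\Phi(m,a)$, we obtain
$\widehat\vartheta=\widehat V\del a$. By Corollary \ref{cor:a},
$W\approx\widehat V^{-1}$. Since $W$ is Hermitian and $\widehat V$ is real, we have
$\widehat V_{ef}\approx\widehat V_{fe}$. The difference of the two sides is independent
of $s$, so it is $0$. Corollary \ref{cor:exact} now gives $g_H\approx\widehat g_s$.

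The K\"ahler form of $\widehat g_s$ is $4\pi\ii$ times
\[
 \sum_{e,f}\widehat V_{ef}\,dm_e\wedge d\bar m_f+\sum_e\widehat\vartheta_e\wedge da_e .
\]
The exterior derivative of this form is independent of $s$. It is also $\approx0$,
because $d\omega_H=0$. Hence it vanishes. Its coefficient of
$dm_f\wedge d\bar m_k\wedge da_e$ is
$\del_{a_e}\widehat V_{fk}+\del_{m_f}\del_{\bar m_k}\widehat\Phi_e$. By the symmetry of
$\widehat V$, this equals
$(\del_{a_f}\del_{a_k}+\del_{m_f}\del_{\bar m_k})\widehat\Phi_e$.

We apply this to the cusp of genus $2$ obtained by joining the corresponding punctures
of two spheres. There $\cU=\cU_3$ and $\widehat\Phi_i=2\ell_ia_i-2c_i$. We obtain
\eqref{eq:PDE}.
\end{proof}

\subsection{The constants of the three-punctured sphere}

In this subsection, $w$ runs over $(1,1,1)$, $(-1,1,1)$, $(1,-1,1)$ and $(1,1,-1)$. Let
$\Pi_3=\{b\in\R^3\mid0<w\cdot b<1\}$. On $\Pi_3$ we have $0<2b_i<1$.

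Let $f_1,f_2$ be the standard basis of $\C^2$, and set $f_3=-f_1-f_2$. Then
$\det(f_i,f_{i+1})=1$ for $i\in\Z/3$. For $m\in\C^3$, consider the following Higgs field
on the trivial bundle:
\[
 \Theta_m=\begin{pmatrix}m_1&m_2-m_1-m_3\\0&-m_1\end{pmatrix}\frac{dz}{z}
 +\begin{pmatrix}-m_2&0\\m_1-m_2-m_3&m_2\end{pmatrix}\frac{dz}{z-1}.
\]
It is the unique trace-free logarithmic field whose residue at the puncture $i$ has the
eigenvector $f_i$ with the eigenvalue $m_i$. This description is cyclically symmetric.

\subsubsection{The unitary case}

The following computation is classical. The same products of Gamma functions occur in
Liouville theory \cite{ZZ}.

\begin{lem}\label{lem:unitary}
For $b\in\Pi_3$, $d+\Theta_b$ is the Chern connection of an irreducible flat metric
$h'_{0,b}$ of determinant $1$. In the frame $(f_i,f_{i+1})$, this metric has the form
\eqref{eq:ends} with the weight $b_i$ and the constant
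\[
 c_i'(0,b)=\frac12\sum_ww_i\log\gamma(w\cdot b)-\log\gamma(2b_i).
\]
\end{lem}

\begin{proof}
The local monodromies have the traces $2\cos2\pi b_i$. These traces determine an
irreducible representation up to conjugacy. The inequalities of $\Pi_3$ are the strict
spherical triangle inequalities, so the traces are realized by an irreducible
representation in $SU(2)$. This gives the metric.

At the puncture $i$ there are flat sections $\varphi_i=z_i^{-b_i}(f_i+O(z_i))$ and
$z_i^{b_i}(f_{i+1}+\text{const}\cdot f_i+O(z_i))$. They are eigenvectors of the monodromy
with distinct eigenvalues. So they are orthogonal, and they have constant norms. This
gives \eqref{eq:ends}, with $e^{c_i'}=|\varphi_i|^2$.

Write $\varphi_1=z^{-b_1}(1-z)^{b_2}(y_1f_1+y_2f_2)$. Eliminating $y_2$, we find
\[
 y_1={}_2F_1(b_2-b_1+b_3,\;b_2-b_1-b_3;\;1-2b_1;\;z),\qquad
 y_2=\frac{z}{b_1-b_2+b_3}\frac{dy_1}{dz}.
\]
We set $b_\pm=b_1+b_2\pm b_3$, and let $z\to1$ along $(0,1)$. Gauss's summation formula
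gives
\[
 \det(\varphi_1,\varphi_2)=y_1(1)
 =\frac{\Gamma(1-2b_1)\,\Gamma(1-2b_2)}{\Gamma(1-b_+)\,\Gamma(1-b_-)} .
\]

Let $\varsigma=|\det(\varphi_1,\varphi_2)|^2e^{-c_1'-c_2'}$. It is the squared sine of
the angle between the two eigenlines. Taking the trace of the product of the first two
monodromies, we obtain
\[
 \cos2\pi b_3=\cos2\pi b_1\cos2\pi b_2-(1-2\varsigma)\sin2\pi b_1\sin2\pi b_2 .
\]
So $\varsigma=\sin\pi b_+\sin\pi b_-/(\sin2\pi b_1\sin2\pi b_2)$. By the reflection
formula,
\[
 e^{c_1'+c_2'}=\frac{\gamma(b_+)\gamma(b_-)}{\gamma(2b_1)\gamma(2b_2)} .
\]
This identity and its cyclic permutations determine the $c_i'$.
\end{proof}

\subsubsection{Small Higgs fields}

In the frame $(|z_i|^{-b_i}f_i,|z_i|^{b_i}f_{i+1})$, we have
$\Theta_m=m_i\sigma\,dz_i/z_i+O(|z_i|^\delta)$, because $0<2b_i<1$. We apply Lemma
\ref{lem:IFT} at $(0,b_0)$ for some $b_0\in\Pi_3$, as in the last step of Proposition
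\ref{prop:ends}. Near $(0,b_0)$, we obtain harmonic metrics $h'_{m,b}$ of $\Theta_m$.
Their constants $c_i'(m,b)$ are smooth, also across $m=0$. We set $o=(0,0,\frac12)$.

\begin{lem}\label{lem:shift}
For small $m\in\cU_3$ and $b$ near $b_0$, the difference $c_i(m,b-o)-c_i'(m,b)$ is
independent of $b$.
\end{lem}

\begin{proof}
The form $\zeta=\det(f_3,\Theta_mf_3)=(m_1+m_2-m_3)\,dz/z(z-1)$ has no zero on the
punctured sphere. So the lines spanned by $f_3$ and $\Theta_mf_3$ identify
$(\C^2,\Theta_m)$ with the Higgs bundle \eqref{eq:frame}, for the spin structure
generated by $\zeta^{1/2}$. Under this identification,
$f_3=(\zeta/2\eta)^{1/2}(e^++e^-)$. Hence $e^\pm=(2\eta/\zeta)^{1/2}\pi^\pm f_3$, where
the eigenprojections $\pi^\pm$ are holomorphic at the punctures.

The function $\eta/\zeta$ is a unit at the first two punctures. It has a simple pole at
the third, where $\pi^-f_3$ vanishes. Therefore $(z_i^{o_i}e^+,z_i^{-o_i}e^-)$ is a
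holomorphic frame at the puncture $i$. Its first vector takes the value
$\lambda_i(m)f_i$ there, with $\lambda_i(m)\neq0$. It follows that $h'_{m,b}$ has the
weights $b-o$ in the frames $\be$. By uniqueness, $h'_{m,b}=h_{m,b-o}$, and the
difference in the lemma is $\log|\lambda_i(m)|^2$.
\end{proof}

\subsubsection{The general case}

\begin{prop}\label{prop:c}
On $\cU_3\times\R^3$, we have
\[
 c_i(m,a)=\int_0^{2a_i}U(x,2m_i)\,dx
 -\frac12\sum_ww_i\int_0^{w\cdot a}U(x+\tfrac12,w\cdot m)\,dx .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:sym}, it is enough to show that the following function vanishes for
each $j$:
\[
 G=\del_{a_j}c_i-2\delta_{ij}U(2a_i,2m_i)
 +\frac12\sum_ww_iw_j\,U(w\cdot a+\tfrac12,w\cdot m).
\]
By Proposition \ref{prop:shape} and the equation for $U$, $G$ satisfies the system
\eqref{eq:PDE}. The sum of the equations with $j=k$ is a Laplace equation, so $G$ is real
analytic. A harmonic metric does not change when $\theta$ is multiplied by a constant
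$\lambda$ of modulus $1$. By \eqref{eq:frame}, we obtain $G(\lambda m,a)=G(m,a)$.

By Lemma \ref{lem:shift}, $G$ extends smoothly to a neighbourhood of $(0,b_0-o)$. The
extension has the same properties, by continuity. Formula \eqref{eq:U} gives
$U(x,0)=-(\log\gamma)'(x)$ for $0<x<1$. Since $U$ has period $1$ in its first variable,
Lemma \ref{lem:unitary} shows that $G(0,a)=0$ near $b_0-o$.

Let $\mu$ and $\mu'$ be multi-indices. If $|\mu|\neq|\mu'|$, then
$\del_m^\mu\del_{\bar m}^{\mu'}G$ vanishes at $m=0$ by the invariance under $\lambda$. If
$|\mu|=|\mu'|$, it equals $(-1)^{|\mu|}\del_a^{\mu+\mu'}G$ by \eqref{eq:PDE}, and again it
vanishes at $m=0$. So $G=0$ near $(0,b_0-o)$. Since $\cU_3\times\R^3$ is connected, $G=0$
everywhere.
\end{proof}

\begin{rem}
Regularized energies of solutions of the sinh-Gordon equation on the three-punctured
sphere have been computed in string theory by integrability methods; see \cite{JaW}. We do
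not use those results.
\end{rem}

\subsection{Main Theorem}

\begin{thm}\label{thm:main}
Let $K\subset\cU$ be compact. On the set of $(m,\xi)$ with $m\in K$ and
$|\re\xi_e|\leq\ell_e$, we have $g_H\approx g_s$. In particular,
$|g_H-g_s|_{g_s}\leq Be^{-\delta\ell}$ for large $\ell$. This set covers the Hitchin fibers
over the $q_{s,m}$ with $m\in K$.
\end{thm}

\begin{proof}
By \eqref{eq:hat} and Proposition \ref{prop:c}, $\widehat\Phi=\Phi$. Since
$\Phi_e=2\ell_ea_e+O(|a|)$, the condition on $\xi$ implies $|a_e|\leq2$ for large $\ell$.
So $(m,a)$ stays in a compact set, and Proposition \ref{prop:shape} gives
$g_H\approx g_s$. In the coordinates $(m,a,\phi)$, the matrix of $g_s$ and its inverse are
bounded by powers of $\bar\ell$. This gives the estimate in the norm of $g_s$. The last
claim is Lemma \ref{lem:chart}.
\end{proof}

\subsection{The moduli space of stable bundles}
\label{ss:NS}

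We take the trivial bundle $\C^2$ on each component of $Y_s$. For a puncture $i$, let
$f_i^+$ be the successor of $f_i$ in the cyclic order of its sphere. We identify the frame
$(f_{i'}^+,-f_{i'})$ on the side $i'$ of $S_e$ with $(f_i,f_i^+)\exp(\xi_e\sigma)$ on the
side $i$. Let $E^0(\xi)$ be the resulting holomorphic bundle on $X_s$. Its determinant is
trivial.

\begin{thm}\label{thm:NS}
Let $\xi+\bar\xi=\Psi(b)$, where $b$ stays in a compact subset of $\Pi$. For large $\ell$,
the bundle $E^0(\xi)$ is stable, and the $\xi_e$ are local coordinates of the moduli space
of stable bundles. We have
\[
 g_H\approx8\pi\sum_{e,f}(\del\Psi/\del b)^{-1}_{ef}\,d\xi_e\,d\bar\xi_f .
\]
\end{thm}

\begin{proof}
On each sphere we use the flat metric $h'_{0,b}$. In the two gluing frames at $e$, it has
the form \eqref{eq:ends}, with the weights $b_e$ and $-b_e$ and the constants $c_i'$ and
$-c_{i'}'$. So the matching condition \eqref{eq:match} reads
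$\xi_e+\bar\xi_e=2\ell_eb_e-c_i'-c_{i'}'$. By Lemma \ref{lem:unitary}, the right hand side
is \eqref{eq:Psi}.

The proof of Proposition \ref{prop:glue} used only \eqref{eq:ends}, the matching condition,
and irreducibility on $Z$. Hence $E^0(\xi)$ has a flat metric $\widetilde he^\psi$ with
$\psi\approx0$. Its connection is irreducible, by the inequality on $Z$ in that proof. So
$E^0(\xi)$ is stable.

We define $\fl_e$ in the frame $(f_i,f_i^+)$. As in Corollary \ref{cor:a},
$\fl_e\approx b_e$. The first identity of Proposition \ref{prop:flux} used only that
$\sigma$ is holomorphic and commutes with $\theta$, which is now $0$. We obtain
$g_H(\del_e,\del_f)\approx8\pi\,\del b_e/\del\bar\xi_f$. This is the asserted formula. The
matrix is invertible, so the $\xi_e$ are coordinates.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BB} O. Biquard, P. Boalch, Wild non-abelian Hodge theory on curves, Compos. Math. 140 (2004).
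\bibitem{BS} I. Biswas, G. Schumacher, Geometry of moduli spaces of Higgs bundles, Comm. Anal. Geom. 14 (2006).
\bibitem{Cao} S. Cao, Asymptotics of Hitchin metrics and modularity of exceptional ALG gravitational instantons, arXiv:2611.25655.
\bibitem{CDP} H.-Y. Chen, N. Dorey, K. Petunin, Wall crossing and instantons in compactified gauge theory, JHEP (2010).
\bibitem{DW} G. Daskalopoulos, R. Wentworth, Local degeneration of the moduli space of vector bundles and factorization of rank two theta functions I, Math. Ann. 297 (1993).
\bibitem{DN} D. Dumas, A. Neitzke, Asymptotics of Hitchin's metric on the Hitchin section, Comm. Math. Phys. 367 (2019).
\bibitem{Fr} L. Fredrickson, Exponential decay for the asymptotic geometry of the Hitchin metric, Comm. Math. Phys. 375 (2020).
\bibitem{FY} L. Fredrickson, A. Yae, Hyperk\"ahler degenerations from parabolic $SL(2,\C)$-Higgs bundles moduli spaces on the punctured sphere to hyperpolygon spaces, arXiv:2601.10656.
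\bibitem{Ga} D. Gaiotto, $N=2$ dualities, JHEP (2012).
\bibitem{GMN1} D. Gaiotto, G. Moore, A. Neitzke, Four-dimensional wall-crossing via three-dimensional field theory, Comm. Math. Phys. 299 (2010).
\bibitem{GMN2} D. Gaiotto, G. Moore, A. Neitzke, Wall-crossing, Hitchin systems, and the WKB approximation, Adv. Math. 234 (2013).
\bibitem{GM} T. Grimm, A. Mohseni, Asymptotic limits in class-$\mathcal S$ theories and non-Abelian Hodge theory, arXiv:2609.26883.
\bibitem{HHM} L. Heller, S. Heller, C. Meneses, Semiclassical limits of strongly parabolic Higgs bundles and hyperpolygon spaces, arXiv:2512.24236.
\bibitem{Hi} N. Hitchin, The self-duality equations on a Riemann surface, Proc. London Math. Soc. 55 (1987).
\bibitem{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om, M. Ro\v cek, Hyperk\"ahler metrics and supersymmetry, Comm. Math. Phys. 108 (1987).
\bibitem{JaW} R. Janik, A. Wereszczy\'nski, Correlation functions of three heavy operators: the AdS contribution, JHEP (2011).
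\bibitem{JeW} L. Jeffrey, J. Weitsman, Bohr--Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula, Comm. Math. Phys. 150 (1992).
\bibitem{LM} Q. Li, T. Mochizuki, Harmonic metrics of generically regular semisimple Higgs bundles on noncompact Riemann surfaces, Tunis. J. Math. 5 (2023).
\bibitem{LMc} R. Lockhart, R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{MSWW} R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, Asymptotic geometry of the Hitchin metric, Comm. Math. Phys. 367 (2019).
\bibitem{Mo1} T. Mochizuki, Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces, J. Topol. 9 (2016).
\bibitem{Mo2} T. Mochizuki, Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles, arXiv:2305.17638.
\bibitem{Mo3} T. Mochizuki, Comparison of the Hitchin metric and the semi-flat metric in the rank two case, arXiv:2407.05188.
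\bibitem{MS} T. Mochizuki, S. Szab\'o, Asymptotic behaviour of large-scale solutions of Hitchin's equations in higher rank, arXiv:2303.04913.
\bibitem{OV} H. Ooguri, C. Vafa, Summing up Dirichlet instantons, Phys. Rev. Lett. 77 (1996).
\bibitem{SS} N. Seiberg, S. Shenker, Hypermultiplet moduli space and string compactification to three dimensions, Phys. Lett. B 388 (1996).
\bibitem{SW} N. Seiberg, E. Witten, Gauge dynamics and compactification to three dimensions, arXiv:hep-th/9607163.
\bibitem{Si1} C. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, J. Amer. Math. Soc. 1 (1988).
\bibitem{Si2} C. Simpson, Harmonic bundles on noncompact curves, J. Amer. Math. Soc. 3 (1990).
\bibitem{Sw} J. Swoboda, Moduli spaces of Higgs bundles on degenerating Riemann surfaces, Adv. Math. 322 (2017).
\bibitem{Wo} M. Wolf, Infinite energy harmonic maps and degeneration of hyperbolic surfaces in moduli space, J. Differential Geom. 33 (1991).
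\bibitem{ZZ} A. Zamolodchikov, Al. Zamolodchikov, Conformal bootstrap in Liouville field theory, Nuclear Phys. B 477 (1996).
\end{thebibliography}

\end{document}
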